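# Talagrand's inequality for canonical U-processes of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the moment form of Talagrand's inequality to canonical U-statistics of any order with values in any separable Banach space, and hence to suprema over arbitrary classes of kernels. Every supremum over test functions stands outside the expectation, and the constant depends only on the order. Inequalities of this form were known for real-valued and Hilbert-valued kernels. We deduce the result from a two-sided moment estimate that holds for all kernels.

## 1. The problem and the results

Let $F$ be a separable real Banach space. Let $X_i^j$, for $i\in[n]$ and $j\in[d]$, be independent random variables in a Polish space $\Sigma$. For $\mathbf i\in[n]^d$ let $h_{\mathbf i}:\Sigma^d\to F$ be Borel. We write $h_{\mathbf i}$ also for $h_{\mathbf i}(X^1_{i_1},\dots,X^d_{i_d})$. Throughout, $p\ge2$ and $\mathbb E\|h_{\mathbf i}\|^p<\infty$.

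Let $\varepsilon^j_i$ be independent random signs, independent of the $X$'s. Put $\xi^j=(X^j,\varepsilon^j)$, and let $\mathbb E_K$ denote integration over $(\xi^j)_{j\in K}$. The kernels are *canonical* if $\mathbb E_jh_{\mathbf i}=0$ for all $j$ and $\mathbf i$. Set
$$U=\sum_{\mathbf i}h_{\mathbf i},\qquad Z=\sum_{\mathbf i}\varepsilon_{\mathbf i}h_{\mathbf i},\qquad \varepsilon_{\mathbf i}=\varepsilon^1_{i_1}\cdots\varepsilon^d_{i_d}.$$
For canonical kernels, symmetrization in each coordinate gives
$$2^{-d}\|Z\|_q\le\|U\|_q\le2^d\|Z\|_q\qquad(q\ge1).\tag{1}$$
The constants $C,c$, and those implicit in $\lesssim$ and $\asymp$, depend only on the order.

For $d=1$, Talagrand's inequality [17], in the moment form of [10], reads
$$\|U\|_p\lesssim\mathbb E\|U\|+\sqrt p\sup_{\|\varphi\|_{F^*}\le1}\Big(\sum_i\mathbb E\varphi(h_i)^2\Big)^{1/2}+p\,\big\|\max_i\|h_i\|\big\|_p .$$
The problem is to find its counterpart for $d\ge2$. Adamczak and Latała [2, Introduction] describe the extension of the real-valued theory to infinite dimensions as a natural problem. They note that the partial answers usually need geometric assumptions on the space.

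### Previous results

* **Real kernels.** Giné, Latała and Zinn [10] solved the problem for $d=2$, and Adamczak [1] solved it for all $d$.
* **Hilbert spaces.** Adamczak and Latała [2, Theorem 1] solved it for all $d$.
* **General Banach spaces.** The bound of Adamczak [1, Theorem 1] contains expectations of suprema over products of $L_2$ balls. It also has sums over indices where the real-valued theorem has maxima. He replaces the sums by maxima in spaces of type 2, at the cost of strong second moments. The order-two inequality of Clémençon, Lugosi and Vayatis [6] also involves expected suprema of auxiliary processes.
* **Polynomial chaoses**, that is, kernels $a_{\mathbf i}x_1\cdots x_d$. The Banach-valued Gaussian conjecture of Adamczak, Latała and Meller [3] was proved by Bednorz, Martynek and Meller [5] for $d=2$ and by Zhao [18] for all $d$. Zhao also treats variables with $\|X\|_{2q}\le\kappa\|X\|_q$, and obtains explicit formulas using Meller's scalar estimates [14]. His constants depend on $\kappa$, and his general hypothesis forces such moment doubling [18, Lemma 3.2]. General kernels have no uniform doubling property.

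### New results

Split $[d]=K\sqcup J\sqcup L$, with empty parts allowed, and let $\mathcal P$ be a partition of $J$. For fixed $\mathbf i_L$ define
$$\|h\|_{K,\mathcal P}(\mathbf i_L)=\sup_f\ \mathbb E_K\Big\|\sum_{\mathbf i_K,\mathbf i_J}\mathbb E_J\Big[h_{\mathbf i}\prod_{P\in\mathcal P}f^P_{\mathbf i_P}\Big]\Big\|.$$
Here $f^P_{\mathbf i_P}$ is a real function of $(X^j_{i_j})_{j\in P}$, and $\sum_{\mathbf i_P}\mathbb E(f^P_{\mathbf i_P})^2\le1$ for each $P\in\mathcal P$. The resulting quantity is a function of $(X^j_{i_j})_{j\in L}$.

**Theorem A.** *For every $F$, all canonical kernels and all $p\ge2$,*
$$\|U\|_p\le C_d\sum_{K,L,\mathcal P}p^{|L|+|\mathcal P|/2}\,\Big\|\max_{\mathbf i_L}\|h\|_{K,\mathcal P}(\mathbf i_L)\Big\|_p .\tag{2}$$
*Consequently, if $\max_{\mathbf i_L}\|h\|_{K,\mathcal P}(\mathbf i_L)\le A_{K,L,\mathcal P}$ almost surely, then for $t>0$,*
$$\mathbb P\big(\|U\|>C\,\mathbb E\|U\|+t\big)\le C\exp\Big(-c\min_{K\ne[d],\,L,\,\mathcal P}\big(t/A_{K,L,\mathcal P}\big)^{2/(2|L|+|\mathcal P|)}\Big).$$

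The term $K=[d]$ in (2) is $\mathbb E\|U\|$. In a Hilbert space, bounding $\mathbb E_K\|\cdot\|$ by the $L_2$ norm recovers [2, Theorem 1]. For general $F$ the theorem is, to my knowledge, new already for $d=2$. In that case it gives the following.

**Corollary.** *Let $X,Y,X_1,\dots,X_n$ be i.i.d., with $n\ge2$. Let $\mathcal H$ be a countable, uniformly bounded class of real symmetric canonical kernels, and put $V=\sup_{h\in\mathcal H}|\sum_{i\ne j}h(X_i,X_j)|$. Define*
$$\beta=\sup_{\|f\|_2\le1}\mathbb E\sup_h\Big|\sum_j\mathbb E_X[h(X,X_j)f(X)]\Big|,\qquad \gamma=\sup_x\mathbb E\sup_h\Big|\sum_jh(x,X_j)\Big|.$$
*For $t\ge2$, with probability at least $1-e^{-t}$,*
$$\begin{aligned}V\lesssim{}&\mathbb EV+\sqrt t\,\big(n\sup_h\|h\|_2+\sqrt n\,\beta\big)+t\,\big(n\sup_h\|h\|_{L_2\to L_2}+\gamma\big)\\&+t^{3/2}\sqrt n\sup_{h,x}\|h(x,Y)\|_2+t^2\sup_h\|h\|_\infty .\end{aligned}$$

Theorem A follows from an estimate that is sharp for every individual array of kernels. Let $\mathcal I_L$ be the family of tuples $I=(I_j)_{j\in L}$ of subsets of $[n]$ with $|I_j|\le p$. Let $Z_I$ be the part of the sum $Z$ in which $i_j\in I_j$ for all $j\in L$. Regard $Z_I$ as a random element of $F_K=L_1(\xi^K;F)$, and put
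$$W_{K,L}=\bigg\|\ \sup_{\|\Lambda\|_{F_K^*}\le1}\Big\|\max_{I\in\mathcal I_L}|\Lambda(Z_I)|\Big\|_{L_p(\varepsilon^L,\xi^J)}\bigg\|_{L_p(X^L)} .$$

**Theorem B.** *For arbitrary kernels and $p\ge2$,*
$$\|Z\|_p\asymp\sum_{K\cap L=\emptyset}W_{K,L}.$$
*For canonical kernels the same holds for $\|U\|_p$.*

Here $W_{[d],\emptyset}=\mathbb E\|Z\|$, and $W_{\emptyset,\emptyset}$ is the weak $p$-th moment. The terms with $L=\emptyset$ correspond to Zhao's split terms [18].

The other terms measure the effect of at most $p$ exceptional points in each sample, and they cannot be omitted. For example, take $d=n=1$ and $F=\ell_\infty^m$. Let $h$ be a uniformly chosen basis vector with probability $\theta$, and zero otherwise. Then $\|Z\|_p=\theta^{1/p}$, while the terms with $L=\emptyset$ equal $\theta$ and $(\theta/m)^{1/p}$.

### Method

Our iteration over the samples parallels an argument of Giné, Kwapień, Latała and Zinn [9, Lemmas 3.6 and 4.2]. After decoupling and randomizing, one applies a concentration inequality in one sample. Its random parameters are themselves norms of sums of independent vectors in the other sample, with values in an $L_2$ or $L_1$ space. A second application controls them, and an operator norm appears as the weak variance.

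For a single real kernel, Fubini's theorem computes the mean of the conditional variance. A supremum over kernels prevents this. Our substitute is Proposition 2: up to an acceptable error, $e^{Cp}$ linear functionals compute the $L_p$ norms of a whole family of chaoses. A maximum over that many functionals costs only a constant factor in $L_p$.

Three other known ideas influenced the proof. The splitting in Lemma 3 is related to the decoupling arguments of [11] and [5]. The greedy construction in Proposition 2 is related to convexified packing [4]. Section 4 uses the classical ghost sample, as in [15].

## 2. Tools

For a finite set $\Omega$, let
$$Q=\{x\in\mathbb R^\Omega:|x|_\infty\le1,\ |x|_2\le\sqrt p\},\qquad |a|_Q=\sup_{x\in Q}\langle a,x\rangle .$$
Let $\varepsilon$ be a vector of independent signs. We use the following published results.

**(T1)** ([8]; [12, Theorem 1].) For every seminorm $N$,
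$$\|N(\varepsilon)\|_p\asymp\mathbb EN(\varepsilon)+\sup_QN .$$

**(T2)** (Talagrand's Sudakov minoration for signs.) If $m\ge e^p$ and $|a_s-a_l|_Q\ge r$ for all distinct $s,l\le m$, then $\mathbb E\max_l|\langle a_l,\varepsilon\rangle|\ge cr$.

This follows from [13, Theorem 4.15]. By that theorem, a set with Rademacher average $b$ is covered by fewer than $e^p$ translates of $Cb(B_1+p^{-1/2}B_2)$.

**(T3)** (Hypercontractivity [7, Chapter 3].) A Banach-valued Rademacher chaos $Y$ of order $k$ satisfies $\|Y\|_{2p}\le3^{k/2}\|Y\|_p$ and $\|Y\|_4\lesssim\|Y\|_1$. By the Paley–Zygmund inequality, there is $\alpha=\alpha(k)$ such that $\mathbb P(\|Y\|\ge\|Y\|_p/2)\ge e^{-\alpha p}$.

**(T4)** (Adamczak [1, Section 3]; also [2, Theorem 1] with $H=\mathbb R$.) For real canonical kernels, (2) holds with only the terms $K=\emptyset$.

We also use the contraction principle: multiplying the signs by numbers in $[-1,1]$ does not increase $\|N(\varepsilon)\|_q$ for $q\ge1$. By separability, all suprema over functionals and test functions may be taken over countable sets.

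**Lemma 1.** *Let $X_i$ be independent, and let $v_i$ be measurable maps into a separable Banach space. Suppose that for every $x$, the norm $\|\sum_i\pm v_i(x_i)\|$ does not depend on the signs. Put*
$$G=\Big\|\sum_iv_i(X_i)\Big\|,\qquad G^*=\max_{|I|\le p}\Big\|\sum_{i\in I}v_i(X_i)\Big\|.$$
*Then $\|G\|_p\lesssim\mathbb EG+\|G^*\|_p$.*

*Proof.* Deleting summands does not increase the norm. The set $A=\{G\le2\mathbb EG\}$ has probability at least $1/2$. By [16, Theorem 3.1.1], with probability at least $1-2^{-k}\mathbb P(A)^{-2}$ there are $x',x''\in A$ such that $X_i\in\{x_i',x_i''\}$ for all but at most $k$ indices.

Take $k=\lceil6p\rceil$. On this event $G\le4\mathbb EG+CG^*$. Hence $t_0=4\mathbb EG+12C\|G^*\|_p$ satisfies
$$\mathbb P(G>t_0)\le4\cdot64^{-p}+12^{-p}\le(8\cdot3^p)^{-1}.$$
Now $G$ is also the norm of the sum of the independent symmetric vectors $\varepsilon_iv_i(X_i)$. The Hoffmann-Jørgensen inequality [13, Proposition 6.8] therefore gives
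$$\mathbb EG^p\le2\cdot3^p\big(\mathbb E\max_i\|v_i(X_i)\|^p+t_0^p\big).$$
The maximum is at most $G^*$. ∎

## 3. Norming a family of chaoses by few functionals

Identify a real $k$-tensor $y\in\mathbb R^{\Omega^k}$ with a $k$-linear form, and put
$$|||y|||=\|y(\varepsilon^1,\dots,\varepsilon^k)\|_p .$$
Call a linear functional $\psi$ *admissible* if $|\psi(y)|\le|||y|||$ for all tensors $y$. By the Hahn–Banach theorem, it then has the form
$$\psi(y)=\mathbb E\big[w\cdot y(\varepsilon^1,\dots,\varepsilon^k)\big],\qquad\|w\|_{p/(p-1)}\le1.\tag{3}$$
For a nonempty bounded set $T$ of $k$-tensors define
$$R(T)=\sup_{y\in T}|||y|||,\qquad S(T)=\sum_{j=1}^k\Big\|\mathbb E_{\varepsilon^j}\sup_{y\in T}|y(\varepsilon^1,\dots,\varepsilon^k)|\Big\|_p .$$

**Proposition 2.** *There is a set $\Psi$ of at most $e^{Cp}$ admissible functionals such that*
$$|||y|||\lesssim\max_{\psi\in\Psi}|\psi(y)|+S(T)\qquad\text{for all }y\in T.$$

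For $k=0$, tensors are scalars and the identity functional suffices. We prove the general case by induction, together with Lemma 3 below.

For $k\ge1$, let $y[x]=y(\cdot,\dots,\cdot,x)$, which is a $(k-1)$-tensor. Put
$$T[x]=\{y[x]:y\in T\},\qquad\rho(y)=\sup_{x\in Q}|||y[x]|||,\qquad\rho(T)=\sup_{y\in T}\rho(y).$$
The maps $x\mapsto|||y[x]|||$ and $x\mapsto S(T[x])$ are seminorms. Fubini's theorem and (T1) give
$$|||y|||\asymp\mathbb E|||y[\varepsilon]|||+\rho(y),\qquad\|S(T[\varepsilon])\|_p\le S(T),\qquad\sup_{x\in Q}S(T[x])\lesssim S(T).\tag{4}$$

**Lemma 3.** *Assume Proposition 2 for order $k-1$. Let $T$ be a bounded set of $k$-tensors, and let $\varepsilon,\varepsilon'$ be independent sign vectors. There is a function $\Delta(\varepsilon,\varepsilon')\ge0$ with $\mathbb E\Delta\lesssim S(T)+\rho(T)$ such that*
$$|||y[\varepsilon]|||\le C|||y[\varepsilon']|||+\Delta(\varepsilon,\varepsilon')\qquad\text{for all }y\in T.$$

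*Proof.* Put $a=(\varepsilon+\varepsilon')/2$ and $b=(\varepsilon-\varepsilon')/2$. Given $a$, the vector $b$ consists of independent signs on the zero set of $a$, and vanishes elsewhere.

Let $\Psi_a$ be given by Proposition 2 for $T[a]$, and put $N_\psi(x)=\sup_{y\in T}|\psi(y[x])|$. Since $\varepsilon=2a-\varepsilon'$ and $a=\varepsilon'+b$,
$$|||y[\varepsilon]|||\le|||y[\varepsilon']|||+2|||y[a]|||\lesssim|||y[\varepsilon']|||+\max_{\psi\in\Psi_a}N_\psi(b)+S(T[a]).$$
It remains to bound the expectations of the last two terms. The triangle inequality and (4) give $\mathbb ES(T[a])\le S(T)$.

For any admissible $\psi$, formula (3) and Hölder's inequality give
$$\mathbb EN_\psi(\varepsilon)\le\mathbb E\Big[|w|\ \mathbb E_{\varepsilon^k}\sup_{y\in T}|y(\varepsilon^1,\dots,\varepsilon^k)|\Big]\le S(T).$$
Also $\sup_QN_\psi\le\rho(T)$. By contraction and (T1),
$$\mathbb E\Big[\max_{\psi\in\Psi_a}N_\psi(b)\,\Big|\,a\Big]\le|\Psi_a|^{1/p}\sup_{\psi\text{ admissible}}\|N_\psi(\varepsilon)\|_p\lesssim S(T)+\rho(T).\qquad∎$$

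*Proof of Proposition 2 for order $k$.* Passing to the closed absolutely convex hull does not change $S=S(T)$. We may therefore assume that $T$ is compact, convex and symmetric. We may also assume $S>0$, since otherwise $T=\{0\}$.

**Step 1: norming $\rho$.** Let $\alpha$ be as in (T3) for order $k-1$. Put
$$q=e^{-\alpha p},\qquad m=\lceil2e^p/q\rceil,\qquad\eta=\tfrac14e^{-3\alpha-4}.$$
Then $m^2(4\eta)^p\le q/4$. Let $r=C_0S$, where $C_0$ is chosen below. Select pairs $(y_l,x_l)\in T\times Q$, for as long as possible, such that
$$|||y_l[x_l]|||\ge r,\qquad|||y_l[x_s]|||\le\eta r\quad\text{for }s<l.$$

We claim that fewer than $m$ pairs can be selected. Suppose that there are $m$. Write $\omega=(\varepsilon^1,\dots,\varepsilon^{k-1})$, and call $l$ *good* if $|y_l(\omega,x_l)|\ge r/2$.

By (T3), the proportion of good indices has mean at least $q$. So with probability at least $q/2$ there are at least $mq/2\ge e^p$ good indices. By Markov's inequality,
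$$\mathbb P\big(|y_l(\omega,x_s)|>r/4\text{ for some }s<l\big)\le m^2(4\eta)^p\le q/4 .$$
Hence, with probability at least $q/4$, there are at least $e^p$ good indices, and any two of them, $s<l$, satisfy
$$|y_s(\omega,\cdot)-y_l(\omega,\cdot)|_Q\ge|y_s(\omega,x_s)-y_l(\omega,x_s)|\ge r/4 .$$
On this event (T2) gives $\mathbb E_{\varepsilon^k}\sup_T|y(\omega,\varepsilon^k)|\ge cr/4$. Thus
$$S\ge(q/4)^{1/p}cr/4\ge ce^{-\alpha}r/8 .$$
This is false when $C_0>8e^\alpha/c$, which proves the claim.

When the selection stops, every $y\in T$ with $\max_s|||y[x_s]|||\le\eta r$ has $\rho(y)\le r$. Scaling an arbitrary $y\in T$ down until it meets this condition gives
$$\rho(y)\le r+\eta^{-1}\max_s|||y[x_s]|||.$$
Apply the induction hypothesis to each $T[x_s]$. By (4), $S(T[x_s])\lesssim S$, and the resulting functionals $y\mapsto\psi(y[x_s])$ become admissible after division by a constant. We obtain a set $\Psi_1$ of at most $e^{Cp}$ admissible functionals with
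$$\rho(y)\lesssim\max_{\psi\in\Psi_1}|\psi(y)|+S\qquad(y\in T).$$

**Step 2: tensors with small $\rho$.** The set
$$T_0=\{y\in T:\max_{\psi\in\Psi_1}|\psi(y)|\le S\}$$
is compact, convex and symmetric, and $\rho(T_0)\lesssim S$. Apply Lemma 3 to $T_0$. By averaging, there is a fixed sign vector $z$ with
$$\mathbb E_\varepsilon\big[\Delta(z,\varepsilon)+\Delta(\varepsilon,z)\big]+S(T_0[z])\lesssim S .$$
Using the lemma in both directions, together with (4), we obtain for $y\in T_0$
$$|||y[z]|||\lesssim|||y|||+S,\qquad|||y|||\lesssim|||y[z]|||+S.\tag{5}$$

Apply the induction hypothesis to $T_0[z]$. By the second inequality in (5), we get at most $e^{Cp}$ functionals $\lambda(y)=\psi(y[z])$ such that
$$|||y|||\lesssim\max_\lambda|\lambda(y)|+S\qquad(y\in T_0).$$

These functionals need not be admissible, so we correct them. Let $g$ be the norm on $\operatorname{span}T_0$ whose unit ball is $T_0$. The first inequality in (5) and homogeneity give
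$$|\lambda(y)|\le C|||y|||+CSg(y)\qquad(y\in\operatorname{span}T_0).$$
Give $\mathbb R^{\Omega^k}\oplus\operatorname{span}T_0$ the norm $(y,y')\mapsto C|||y|||+CSg(y')$, and extend the functional $(y,y)\mapsto\lambda(y)$ by Hahn–Banach. This gives $\lambda=\lambda_1+\lambda_2$ on $T_0$, where $\lambda_1/C$ is admissible and $|\lambda_2|\le CS$ on $T_0$. Let $\Psi_2$ consist of the functionals $\lambda_1/C$. Then
$$|||y|||\lesssim\max_{\psi\in\Psi_2}|\psi(y)|+S\qquad(y\in T_0).$$

**Step 3: all of $T$.** For $y\in T$ put $t=\max\{1,\ S^{-1}\max_{\Psi_1}|\psi(y)|\}$. Then $y/t\in T_0$, so $|||y|||\lesssim\max_{\Psi_2}|\psi(y)|+tS$. The set $\Psi=\Psi_1\cup\Psi_2$ has the required properties. ∎

The next statement also follows from the Rademacher case of [18]. We include its short proof. Section 4 will need the stronger Proposition 2.

**Lemma 4.** $\ \big\|\sup_{y\in T}|y(\varepsilon^1,\dots,\varepsilon^k)|\big\|_p\lesssim S(T)+R(T)$.

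*Proof.* The case $k=0$ is trivial. Apply the induction hypothesis conditionally on $\varepsilon^k$. Then use (4), and apply (T1) to the seminorm $x\mapsto R(T[x])$. The left side is at most a constant times
$$S(T)+\mathbb ER(T[\varepsilon])+\rho(T).$$
Averaging Lemma 3 over $\varepsilon'$ and then taking the supremum over $y$ gives
$$\mathbb ER(T[\varepsilon])\lesssim R(T)+S(T)+\rho(T).$$
Finally, $\rho(T)\lesssim R(T)$ by (4). ∎

## 4. Restricting to a random half

Take $\Omega=[n]\times\{-1,1\}$. Let $\sigma^1,\dots,\sigma^d$ be independent sign vectors in $\mathbb R^n$, and put
$$\Gamma_j=\{(i,-\sigma^j_i):i\in[n]\}.$$
For $A\subset\Omega^d$, let $y|_A$ be the tensor $y$ with its entries outside $A$ set to zero.

**Lemma 5.** *Let $T$ be a bounded set of $d$-tensors, and let $0<\delta<1$. There is $\Delta(\sigma)\ge0$ with $\|\Delta\|_p\lesssim S(T)+\delta R(T)$ such that for all $y\in T$,*
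$$|||y|||\le C\max_{B_1,\dots,B_d}|||\,y|_{\prod_j(\Gamma_j\cup B_j)}|||+\Delta(\sigma).$$
*The maximum is over $B_j\subset\Omega\setminus\Gamma_j$ with $|B_j|\le p/\delta^2$. The constants do not depend on $\delta$.*

*Proof.* Write $S=S(T)$ and $R=R(T)$. We may assume $T\ne\{0\}$. First fix an admissible $\psi$ and a coordinate $j$.

For $x\in\mathbb R^\Omega$, let $x\cdot_jy$ be the tensor with entries $x_{u_j}y_{u_1\dots u_d}$. Define $r(y)\in\mathbb R^\Omega$ and $a(y)\in\mathbb R^n$ by
$$\langle r(y),x\rangle=\psi(x\cdot_jy),\qquad a_i(y)=r_{(i,1)}(y)-r_{(i,-1)}(y).$$
Contraction gives $|a(y)|_1\le|r(y)|_1\le R$ for $y\in T$.

Let $\tau$ be an independent sign vector on $\Omega$. By (3) and Hölder's inequality,
$$\mathbb E_\tau\sup_{y\in T}|\langle r(y),\tau\rangle|\le\mathbb E_\varepsilon\Big[|w|\ \mathbb E_\tau\sup_{y\in T}|y(\varepsilon^1,\dots,\tau\varepsilon^j,\dots,\varepsilon^d)|\Big]\le S .$$
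Contraction on the two halves of $\Omega$ then gives $\mathbb E\sup_T|\langle a(y),\sigma^j\rangle|\le2S$. Apply (T2) to a maximal $CS$-separated subset of $a(T)$. This partitions $T$ into at most $e^p$ sets $T_l$, with points $a^l\in a(T)$, such that
$$|a(y)-a^l|_Q\lesssim S\qquad(y\in T_l).$$

Let $D_l=\{i:|a^l_i|>\delta^2R/p\}$. Then $|D_l|\le p/\delta^2$, and
$$|a^l1_{D_l^c}|_Q\le\sqrt p\,\big(|a^l|_1\,\delta^2R/p\big)^{1/2}\le\delta R .$$
Hence $|a(y)1_{D_l^c}|_Q\lesssim S+\delta R$ on $T_l$. By (T1) and contraction,
$$e_{\psi,l}:=\sup_{y\in T_l}\Big|\sum_{i\notin D_l}\sigma^j_ia_i(y)\Big|\quad\text{satisfies}\quad\|e_{\psi,l}\|_{L_p(\sigma^j)}\lesssim S+\delta R.\tag{6}$$

Define $x^l\in[0,1]^\Omega$ to be $1/2$ on $D_l\times\{-1,1\}$, to be $1$ on the rest of $\Gamma_j$, and to vanish elsewhere. The identity
$$r_{(i,1)}+r_{(i,-1)}=2r_{(i,-\sigma^j_i)}+\sigma^j_ia_i$$
gives
$$|\psi(y)|\le2|\psi(x^l\cdot_jy)|+e_{\psi,l}\qquad(y\in T_l).\tag{7}$$
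Each functional $y\mapsto\psi(x^l\cdot_jy)$ is again admissible, by contraction.

Now start with the set $\Psi_0$ given by Proposition 2. For $j=1,\dots,d$, apply the construction in coordinate $j$ to every $\psi\in\Psi_{j-1}$, and let $\Psi_j$ be the set of new functionals. Then $|\Psi_j|\le e^{(C+j)p}$, and $\Psi_{j-1}$ depends only on $\sigma^1,\dots,\sigma^{j-1}$.

Conditioning on these vectors and using (6), we see that $\Delta_j=\max_{\psi\in\Psi_{j-1},\,l}e_{\psi,l}$ satisfies $\|\Delta_j\|_p\lesssim S+\delta R$. Iterating (7) gives
$$|||y|||\lesssim\max_{\psi\in\Psi_d}|\psi(y)|+S+\sum_j\Delta_j\qquad(y\in T).$$
Each $\psi\in\Psi_d$ is admissible and depends only on the entries of $y$ in one set $\prod_j(\Gamma_j\cup B_j)$ of the stated form. The lemma follows. ∎

## 5. Proof of Theorem B

### Lower bound

If $|I_j|\le p$, then $\varepsilon^j1_{I_j}\in Q$. Iterating (T1) shows that $|y(x^1,\dots,x^k)|\lesssim|||y|||$ whenever all $x^j\in Q$. Therefore, pointwise,
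$$\max_{I\in\mathcal I_L}|\Lambda(Z_I)|\lesssim\|\Lambda(Z)\|_{L_p(\varepsilon^L)}.$$
Since $|\Lambda(Z)|\le\mathbb E_K\|Z\|$, Jensen's inequality gives $W_{K,L}\lesssim\|Z\|_p$.

### Upper bound

Put $W=\sum_LW_{\emptyset,L}$. It suffices to prove, for every separable Banach space,
$$\|Z\|_p\lesssim\sum_{j=1}^d\big\|\mathbb E_j\|Z\|\big\|_p+W.\tag{8}$$
Indeed, $\mathbb E_j\|Z\|$ is the norm in $F_{\{j\}}$ of a randomized sum of order $d-1$. The parameter of that sum indexed by $(K,L)$ is $W_{K\cup\{j\},L}$. So the theorem follows from (8) by induction on $d$.

We prove (8) itself by induction on $d$. For $d=0$ it is the identity $\|Z\|=\sup_\varphi|\varphi(Z)|$. Here and below, $\varphi$ ranges over the unit ball of $F^*$. For $d\ge1$ define the finite quantities
$$s=\sum_j\big\|\mathbb E_{\varepsilon^j}\|Z\|\big\|_p,\qquad u=\Big\|\sup_\varphi\|\varphi(Z)\|_{L_p(\varepsilon)}\Big\|_{L_p(X)}.$$

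**Step 1: $\|Z\|_p\lesssim s+u$.** Apply Lemma 4, conditionally on $X$, to the set of tensors $(\varphi(h_{\mathbf i}))_{\mathbf i}$.

**Step 2: $u\lesssim s+W$.** Take two independent copies $(X^j_{(i,1)})$ and $(X^j_{(i,-1)})$ of the whole sample, and independent signs $\sigma$. Realize $X$ and a ghost sample $\tilde X$ as
$$X^j_i=X^j_{(i,\sigma^j_i)},\qquad\tilde X^j_i=X^j_{(i,-\sigma^j_i)}.$$
Then $X$, $\tilde X$ and $\sigma$ are independent.

Let $y_\varphi$ be the tensor on $\Omega^d$ whose entry at $((i_j,t_j))_{j\le d}$ is
$$\varphi\big(h_{\mathbf i}(X^1_{(i_1,t_1)},\dots,X^d_{(i_d,t_d)})\big).$$
The set $T=\{y_\varphi\}$ depends only on the double sample, so it is independent of $\sigma$. Splitting according to the $2^d$ values of $(t_j)$ gives
$$\|S(T)\|_p\le2^ds,\qquad\|R(T)\|_p\le2^du .$$
Apply Lemma 5 conditionally on the double sample. Take the smallest possible $\Delta$, which is jointly measurable. Then $\|\Delta\|_p\lesssim s+\delta u$.

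By contraction, $\|\varphi(Z)\|_{L_p(\varepsilon)}\le|||y_\varphi|||$. Split $\prod_j(\Gamma_j\cup B_j)$ into the sets $\prod_{j\in L}B_j\times\prod_{j\notin L}\Gamma_j$, for $L\subset[d]$. Split each $B_j$ further into $O(\delta^{-2})$ sets of size at most $p$. Points of $B_j$ belong to the sample $X^j$, while $\Gamma_j$ indexes $\tilde X^j$. Thus, for all $\varphi$,
$$\|\varphi(Z)\|_{L_p(\varepsilon)}\le C\delta^{-2d}\sum_L\Big\|\max_{I\in\mathcal I_L}\big|\varphi\big(Z_I(X^L,\tilde X^{L^c})\big)\big|\Big\|_{L_p(\varepsilon)}+\Delta .$$

The left side does not depend on $\tilde X$. Take the $L_p(\tilde X)$ norm with $X,\sigma,\varphi$ fixed, then the supremum over $\varphi$, and then the $L_p(X,\sigma)$ norm. This gives
$$u\le C\delta^{-2d}W+Cs+C\delta u .$$
Choose $\delta=1/(2C)$ and absorb the last term.

**Step 3: $s\lesssim\sum_j\|\mathbb E_j\|Z\|\|_p+W$.** By symmetry it suffices to treat the summand $j=1$ of $s$. For $I\subset[n]$, let $Z_I$ be the part of $Z$ with $i_1\in I$. Apply Lemma 1 in the space $L_1(\varepsilon^1;F)$, conditionally on $\xi^2,\dots,\xi^d$. It gives
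$$\big\|\mathbb E_{\varepsilon^1}\|Z\|\big\|_p\lesssim\big\|\mathbb E_1\|Z\|\big\|_p+\|G^*\|_p,\qquad G^*=\max_{|I|\le p}\mathbb E_{\varepsilon^1}\|Z_I\| .$$

For fixed $X^1$, the variable $G^*$ is the norm of the randomized sum $\hat Z=(Z_I)_{|I|\le p}$. This sum has order $d-1$ and takes values in
$$\hat F=\Big(\bigoplus_{|I|\le p}L_1(\varepsilon^1;F)\Big)_{\ell_\infty}.$$
Apply (8) to $\hat Z$, and then take the $L_p(X^1)$ norm. We bound the two kinds of terms that result.

First, $G^*\le\mathbb E_{\varepsilon^1}\|Z\|$ by contraction. Hence $\|\mathbb E_jG^*\|_p\le\|\mathbb E_j\|Z\|\|_p$ for $j\ge2$.

Second, fix $L\subset\{2,\dots,d\}$, and let $J$ be its complement in $\{2,\dots,d\}$. The unit ball of $\hat F^*$ is the convex hull of the functionals
$$\Phi(v)=2^{-n}\sum_{z\in\{-1,1\}^n}\varphi_z\big(v_I(z)\big),\qquad|I|\le p,\quad\|\varphi_z\|\le1 .$$
By convexity it is enough to consider these. For such a $\Phi$,
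$$\begin{aligned}\Big\|\max_{I'\in\mathcal I_L}|\Phi(\hat Z_{I'})|\Big\|_{L_p(\varepsilon^L,\xi^J)}&\le\max_z\Big\|\max_{I'}\big|\varphi_z\big(Z_{(I,I')}|_{\varepsilon^1=z}\big)\big|\Big\|_{L_p(\varepsilon^L,\xi^J)}\\&\le2\sup_\varphi\Big\|\max_{I'}|\varphi(Z_{(I,I')})|\Big\|_{L_p(\varepsilon^1,\varepsilon^L,\xi^J)}.\end{aligned}$$
The last inequality holds because $\varepsilon^1$ agrees with $z$ on $I$ with probability at least $2^{-p}$. So the term indexed by $L$ contributes at most $2W_{\emptyset,L\cup\{1\}}$.

This completes Step 3 and proves (8). The statement about $U$ follows from (1). ∎

## 6. Proofs of Theorem A and the Corollary

Let $\mathcal R$ denote the sum on the right of (2). By (1), it suffices to show $\|Z\|_p\lesssim\mathcal R$.

**The case $p\ge4$.** Fix $[d]=K\sqcup J\sqcup L$ and $\Lambda$ in the unit ball of $F_K^*$. The real kernels
$$g_{\mathbf i_L,\mathbf i_J}=\Lambda\Big(\sum_{\mathbf i_K}\varepsilon_{\mathbf i_K}h_{\mathbf i}\Big)$$
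are canonical in the coordinates $J$. With $Y_{\mathbf i_L}=\sum_{\mathbf i_J}\varepsilon_{\mathbf i_J}g_{\mathbf i_L,\mathbf i_J}$, we have
$$\max_{I\in\mathcal I_L}|\Lambda(Z_I)|\le p^{|L|}\Big(\sum_{\mathbf i_L}|Y_{\mathbf i_L}|^p\Big)^{1/p}.$$
Apply (1) and (T4) to each $Y_{\mathbf i_L}$, conditionally on $X^L$, and bound the maxima of $p$-th powers by sums. This gives
$$\Big\|\max_I|\Lambda(Z_I)|\Big\|_{L_p(\varepsilon^L,\xi^J)}\lesssim\sum_{M,\mathcal P}\Big\|p^{\nu}\Big(\sum_{\mathbf i_M}a(\mathbf i_M)^p\Big)^{1/p}\Big\|_{L_p(X^{M\setminus L})}.\tag{9}$$
Here $L\subset M\subset L\cup J$, the partition $\mathcal P$ is of $J\setminus M$, and
$$\nu=|M|+|\mathcal P|/2\le d,\qquad a(\mathbf i_M)=\|g\|_{\emptyset,\mathcal P}(\mathbf i_M).$$

We have two bounds on $a$ that do not depend on $\Lambda$. By (1) in the coordinates $K$,
$$a(\mathbf i_M)\le2^{|K|}H,\qquad H:=\max_{\mathbf i_M}\|h\|_{K,\mathcal P}(\mathbf i_M).$$
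By Cauchy–Schwarz and the orthogonality of the signs,
$$\sum_{\mathbf i_M}a(\mathbf i_M)^2\le\sum_{\mathbf i_L,\mathbf i_J}\mathbb E_{J\setminus M}\,g_{\mathbf i_L,\mathbf i_J}^2=\mathbb E\big[\Lambda(Z)^2\mid X^M\big]\le D^2,$$
where $D^2:=\mathbb E[\|Z\|^2\mid X^M]$. Jensen's inequality gives $\|D\|_p\le\|Z\|_p$.

Since $p^{2\nu/p}\lesssim1$ and $2/p\le1/2$, the weighted arithmetic–geometric mean inequality gives, for $0<\delta<1$,
$$p^\nu\Big(\sum_{\mathbf i_M}a(\mathbf i_M)^p\Big)^{1/p}\lesssim(p^\nu H)^{1-2/p}D^{2/p}\le\delta^{-1}p^\nu H+\delta D .$$
Insert this in (9), take the supremum over $\Lambda$, and then take the $L_p(X^L)$ norm. We obtain
$$W_{K,L}\lesssim\delta^{-1}\mathcal R+\delta\|Z\|_p .$$
Theorem B, with $\delta$ small enough, now gives $\|Z\|_p\lesssim\mathcal R$.

**The case $2\le p\le4$.** For $0\le k\le d$ put
$$G_k=\max_{i_1,\dots,i_k}\mathbb E_\varepsilon\Big\|\sum_{i_{k+1},\dots,i_d}\varepsilon_{\mathbf i}h_{\mathbf i}\Big\|.$$
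Contraction gives $G_k\le G_0$, and (T3) gives $\|Z\|_p\lesssim\|G_0\|_p$. Apply Lemma 1 to the $k$-th sample, in an $\ell_\infty$-sum of copies of $L_1(\varepsilon;F)$. It gives
$$\|G_{k-1}\|_p\lesssim\|\mathbb E_kG_0\|_p+\|G_k\|_p .$$
Hence
$$\|Z\|_p\lesssim\sum_k\big\|\mathbb E_k\|Z\|\big\|_p+\big\|\max_{\mathbf i}\|h_{\mathbf i}\|\big\|_p .$$
Induction on $d$ in the spaces $F_{\{k\}}$, followed by (1), bounds $\|Z\|_p$ by a constant times the terms of $\mathcal R$ with $J=\emptyset$. This proves (2).

**The tail bound.** Use $\mathbb P(\|U\|>e\|U\|_p)\le e^{-p}$, with $p$ equal to a small constant times the minimum in the statement. If this value is below $2$, the bound is trivial for $C\ge e^2$. ∎

*Proof of the Corollary.* By monotone convergence we may assume that $\mathcal H$ is finite. Take $F=\ell_\infty(\mathcal H)$ and $h_{ij}=(h)_{h\in\mathcal H}$ for all $i,j$. Let $Z^\circ$ be the off-diagonal part of $Z$. Decoupling [7, Theorem 3.1.1] and (1) give $\|V\|_q\asymp\|Z^\circ\|_q$ for $q\ge1$.

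Restricting a randomized sum to the entries $(i,\pi(i))$, for a permutation $\pi$, does not increase its $L_q$ norm. To see this, multiply $\varepsilon^1_i$ and $\varepsilon^2_{\pi(i)}$ by a common new sign, independently for each $i$, and average over the new signs. Taking $\pi$ to be the identity gives $\|Z^\circ\|_q\le2\|Z\|_q$. The diagonal sum has the same law as the sum along a cyclic shift, which is part of $Z^\circ$. This gives $\|Z\|_q\le2\|Z^\circ\|_q$.

Thus $\|V\|_q\asymp\|U\|_q$ for all $q\ge1$. In the definition of $\|h\|_{K,\mathcal P}$, the sum of the test functions of a block $P$ has $L_2$ norm at most $n^{|P|/2}$. The terms of (2) with $p=t$ are therefore bounded by constant multiples of the seven terms in the Corollary. Markov's inequality completes the proof. ∎
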